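\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\bZ{\mathbb{Z}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cN{\mathcal{N}}
\def\cF{\mathcal{F}}
\def\Mbar{\overline{\mathcal{M}}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nb}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\begin{document}

\title[Geometric Manin's conjecture for complete intersections]
{Geometric Manin's conjecture\\ for Fano complete intersections\\ of index at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every smooth complete intersection of Fano index at least three, the free rational curves of any given degree form a single irreducible family. In index two we prove that every family of free curves breaks into free lines, and that in each large degree exactly one family has irreducible evaluation fibers. This establishes a form of the Geometric Manin's Conjecture of Lehmann and Tanimoto \cite{LT19}, with no genericity assumption and no further bound on the degrees of the equations. The proof uses an equality of spaces that parallels the equality between the $H^0$-components of the $I$- and $J$-functions, used by Chan, Lau and Tseng \cite{CLT}.
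\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X\subset\bP^N$ be a smooth complex complete intersection of dimension $n\geq3$, cut out by equations $f_1,\ldots,f_r$ of degrees $l_1,\ldots,l_r\geq2$. Then $\Pic(X)$ is generated by the hyperplane class $H$, and
$$-K_X=\iota H,\qquad \iota=N+1-\sum_{j=1}^r l_j.$$
We assume that the {\em index} $\iota$ is positive, so that $X$ is Fano. Denote by $\Mor_d(\bP^1,X)$ the scheme of maps $\phi:\bP^1\to X$ of degree $d$. A nonconstant map is {\em free} if $\phi^*T_X$ is globally generated, and {\em very free} if $\phi^*T_X$ is ample.

A heuristic of Batyrev relates Manin's conjecture on rational points to the number of irreducible components of $\Mor_d(\bP^1,X)$. Some components have to be discarded, just as one discards a thin set of rational points. For example, a Fermat hypersurface of small index contains large linear subspaces, and the curves in them move in families of more than the expected dimension.

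\begin{defn}\label{defn:Manin}
A {\em free component} is an irreducible component $M$ of $\Mor_d(\bP^1,X)$ containing a free map. We call it a {\em Manin component} if the evaluation map $M\to X$, $\phi\mapsto\phi(\infty)$, has irreducible general fiber.
\end{defn}

Lehmann and Tanimoto \cite{LT19} made Batyrev's heuristic precise. We consider their conjecture in the following form.

\begin{conj}[Geometric Manin's Conjecture]\label{conj:GMC}
For all sufficiently large $d$, the scheme $\Mor_d(\bP^1,X)$ has exactly one Manin component.
\end{conj}

\begin{nb}\label{nb:convention}
By Stein factorization, a free component which is not Manin comes from a generically finite cover of $X$ of degree at least two. Definition~\ref{defn:Manin} discards all such components, whereas \cite{LT19} selects the covers to be discarded by their birational invariants. For $\iota\geq3$ the distinction will disappear, because there is only one free component. For $\iota=2$ we use Definition~\ref{defn:Manin} and do not compare the two conventions.
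\end{nb}

Most earlier results in arbitrary dimension are of two kinds. The first concerns {\em general} $X$. After work of Harris-Roth-Starr \cite{HRS04} and Beheshti-Kumar \cite{BK13}, Riedl and Yang \cite{RY19} proved irreducibility for a general hypersurface of index at least three. The second concerns all smooth $X$ of {\em very low degree}. Coskun and Starr \cite{CS09} treated cubics, and Browning-Vishe \cite{BV17} and Browning-Sawin \cite{BS23} used the circle method when $N$ is exponentially large in the degree. In their ranges, these works also control the non-free curves. There are further results in small dimension or coindex, notably for Fano threefolds \cite{BLRT22}. In index two they cover equations of low degree only, even for general $X$.

Our main result applies to every smooth $X$ of index at least two.

\begin{thm}\label{thm:main}
Let $X\subset\bP^N$ be a smooth complete intersection of dimension $n\geq3$ and index $\iota$.
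\begin{enumerate}
\item If $\iota\geq3$, then for every $d\geq1$ the scheme $\Mor_d(\bP^1,X)$ has exactly one free component, and it is a Manin component.
\item Suppose that $\iota=2$, and put $m=\prod_j l_j!$. Every free component of degree $d\geq2$ degenerates to the union of a free curve of degree $d-1$ and a free line. There are at most $\binom{d+m-1}{m-1}$ free components of degree $d$. For all sufficiently large $d$, exactly one of them is a Manin component.
\end{enumerate}
In particular, Conjecture~\ref{conj:GMC} holds whenever $\iota\geq2$.
\end{thm}

Part (2) contains, for these varieties, the movable bend-and-break statement studied in \cite{LT19,BLRT22} and Batyrev's polynomial bound on the number of free components. Part (1) is a special case of a Lefschetz theorem for free curves.

\begin{thm}\label{thm:Lefschetz}
Let $Y$ be a rational homogeneous space or a smooth projective toric variety, and let $L_1,\ldots,L_r$ be globally generated line bundles on $Y$. Let $X\subset Y$ be a smooth connected subvariety of codimension $r$ which is the zero scheme of sections $f_j\in H^0(Y,L_j)$. In the toric case, assume that $X$ meets the open torus. Suppose that $-K_Y-\sum_jL_j$ has degree at least $3$ on every rational curve in $Y$.

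Let $d\in H_2(Y;\bZ)$ be the class of a free curve in $Y$. Then the maps $\bP^1\to X$ of class $d$ have exactly one free component, and it is a Manin component.
\end{thm}

Our construction has a numerical counterpart in an observation of Chan, Lau and Tseng \cite{CLT}. Counts of rational curves through one point appear in the $H^0$-component of the $J$-function. The matching component of the $I$-function is very simple: only the classes that meet all toric divisors nonnegatively survive, and each contributes a ratio of factorials. They used the $1/z^2$-term of this comparison to compute disk invariants.

We work in all degrees, and with spaces instead of numbers. The ratio of factorials is the B\'ezout number of an affine cone $Q_d$, which is cut out of an irreducible cone by the expected number of equations. We show that $Q_d$ is the closure of the space of curves through a very general point, and that the boundary has codimension at least $\iota-1$. By Grothendieck's connectedness theorem, $Q_d$ is connected in codimension one. On the other hand, the space of curves is smooth, so two of its components can meet only in the boundary. For $\iota\geq3$ there is therefore only one component.

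For $\iota=2$ the same argument forces every component to reach a boundary divisor, where a free line breaks off. The components through a point then form a semigroup generated by the $m$ lines through that point, which are the curves counted by the $1/z^2$-term. We finish by finding enough relations in this semigroup, first from monodromy and then from the connectedness of the Fano scheme of lines.

Several ingredients are known. Compactifications by tuples of polynomials go back to Drinfeld and Givental \cite{G96}, and Braverman \cite{B04} expressed $J$-functions of flag manifolds as volumes of spaces of based maps. The smallness of the boundary at a very general point is used in the recent proof of the generalized Mukai conjecture \cite[Section 3]{OAI}, where point descendants are realized as weighted projective degrees. Counting components through trees of low degree curves is the strategy of \cite{HRS04,LT19}. Our monodromy argument is modeled on the Conway-Parker theorem \cite{FV91}, and the use of teeth to connect families follows \cite{GHS03,KT}. What we add is the application of the connectedness theorem to $Q_d$, and the resulting analysis of index two.

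Section~\ref{sec:point} constructs $Q_d$ and compares it with the space of curves. Section~\ref{sec:connected} proves Theorem~\ref{thm:Lefschetz} and Theorem~\ref{thm:main}(1). Section~\ref{sec:index2} proves Theorem~\ref{thm:main}(2). In Section~\ref{sec:discussions} we explain why index one, which we do not settle, is different.

\section{Curves through a point via $I$-functions}\label{sec:point}

The aim of this section is to identify the space that lies behind the $H^0$-component of the $I$-function. The result we need later is Proposition~\ref{prop:closure}.

\subsection{Based maps}\label{subsec:based}

For a smooth projective variety $V$, a point $x\in V$ and a curve class $d$, let $M_d(V,x)$ be the scheme of maps $\phi:\bP^1\to V$ of class $d$ with $\phi(\infty)=x$. At a free map, the evaluation map is smooth and $M_d(V,x)$ is smooth of dimension $-K_V\cdot d$. If $x$ is very general, then every nonconstant map through $x$ is free \cite[II.3.5, II.3.11]{K96}.

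Every free component dominates $V$, and two components cannot meet at a free map. Hence, if $M_d(V,x)$ is nonempty and irreducible for very general $x$, then there is exactly one free component of class $d$, and it is a Manin component.

\subsection{The $H^0$-component of the $J$-function}

Let $X\subset\bP^N$ be as in the introduction, with $\iota\geq2$. The component of the small $J$-function of $X$ in $H^0(X)$ is
$$1+\sum_{d\geq1}\frac{q^d}{z^{\iota d}}\big\langle[pt]\psi^{\iota d-2}\big\rangle^X_{0,1,d}.$$
Givental's mirror theorem \cite{G96} says that, for $\iota\geq 2$, the $J$-function is equal to
$$I_X=q^{H/z}\sum_{d\geq0}q^d\,\frac{\prod_{j=1}^r\prod_{k=1}^{l_jd}(l_jH+kz)}{\prod_{k=1}^d(H+kz)^{N+1}}.$$
Following \cite{CLT}, we keep only the terms in $H^0(X)$. This gives
\begin{equation}\label{eq:point}
\big\langle[pt]\psi^{\iota d-2}\big\rangle^X_{0,1,d}=\frac{\prod_{j=1}^r(l_jd)!}{(d!)^{N+1}}.
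\end{equation}
When $\iota=2$, the $1/z^2$-term has no descendant. It counts the lines through a very general point, each once, since they are free. We recover a classical count.

\begin{lem}\label{lem:lines}
If $\iota=2$, then exactly $m=\prod_jl_j!\geq2$ lines pass through a very general point of $X$.
\end{lem}

For any $d$, the right-hand side of \eqref{eq:point} is a weighted B\'ezout number. It belongs to an affine space with $N+1$ coordinates of each weight $1,\ldots,d$, and to a system with one equation of each weight $1,\ldots,l_jd$ for every $j$. We now construct this system.

\subsection{The cone $Q_d$}

Let $Y$, $L_j$, $f_j$ and $X$ be as in Theorem~\ref{thm:Lefschetz}, and put $c=-K_Y-\sum_jL_j$, so that $c|_X=-K_X$. We weaken the numerical hypothesis of that theorem to
\begin{equation}\label{eq:kappa}
c\cdot C\geq\kappa\quad\text{for every rational curve $C\subset Y$,}
\end{equation}
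where $\kappa\geq2$ is fixed. Let $x\in X$ be very general. In the toric case $x$ lies in the open torus. Let $d$ be the class of a free curve in $Y$.

\begin{lem}\label{lem:ambient}
The scheme $M_d(Y,x)$ is nonempty, smooth and irreducible of dimension $-K_Y\cdot d$.
\end{lem}
\begin{proof}
Suppose that $Y$ is homogeneous. All maps are free, and the space of maps of class $d$ is irreducible \cite{T98,KP01}. The evaluation map is equivariant and the stabilizer of $x$ is connected, so its fiber is irreducible too.

Suppose that $Y$ is toric, with toric prime divisors $D_i$. Since $d$ is a free class, $D_i\cdot d\geq0$ for all $i$. Fix Cox coordinates $(x_i)$ of $x$. By \cite{C95}, a point of $M_d(Y,x)$ is a tuple of polynomials of degrees $D_i\cdot d$ with leading coefficients $x_i$, subject to an open condition on common zeros. The condition holds if all the zeros are distinct. So $M_d(Y,x)$ is a nonempty open subset of an affine space of dimension $\sum_iD_i\cdot d$.
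\end{proof}

Choose a very ample line bundle $L_0$ on $Y$. For $j=0,\ldots,r$, put $e_j=L_j\cdot d$ and trivialize the fiber of $L_j$ at $x$. Let $t$ be the coordinate on $\bP^1\setminus\{\infty\}$. For $\phi\in M_d(Y,x)$, there is a unique isomorphism $\phi^*L_j\cong\cO(e_j\cdot\infty)$ such that pulling back sections gives a linear map
$$F_j:H^0(Y,L_j)\to\bC[t],\qquad F_j(u)=u(x)\,t^{e_j}+\text{lower order terms}.$$
Let $W_d$ be the affine space of all tuples $F=(F_0,\ldots,F_r)$ of linear maps of this shape. We give weight $k$ to the coefficients of $t^{e_j-k}$ in $F_j$. All weights are positive, and the resulting $\bC^\times$-action corresponds to rescaling $t$.

Let $Z_d\subset W_d$ be the closure of the image of $M_d(Y,x)$. It is an irreducible $\bC^\times$-invariant subvariety, so it contains the origin.

\begin{lem}\label{lem:limits}
For every $F\in Z_d$ there are points $t_1,\ldots,t_s\in\bC$ with $s\geq0$, a decomposition $d=d'+\delta_1+\cdots+\delta_s$ in which each $\delta_i$ is a nonempty sum of classes of rational curves, and a map $\phi'\in M_{d'}(Y,x)$ with tuple $F'$, such that
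$$F_j=\prod_{i=1}^s(t-t_i)^{L_j\cdot\delta_i}\cdot F'_j,\qquad j=0,\ldots,r.$$
\end{lem}
\begin{proof}
Write $F$ as the limit of a family of maps over a smooth punctured curve $S\setminus\{0\}$. The family is a rational map $\bP^1\times S\dashrightarrow Y$. Its points of indeterminacy $(t_i,0)$ are common zeros of the polynomials in $F_0$, so $t_i\neq\infty$. Resolve them by a sequence of blow-ups $\pi:\Sigma\to\bP^1\times S$, and let $\Phi:\Sigma\to Y$ be the resulting morphism. The fiber of $\Sigma$ over $0$ is $C+\sum_i\Gamma_i$, where $C$ is the strict transform of $\bP^1\times\{0\}$ and $\Gamma_i$ is an effective sum of rational curves lying over $(t_i,0)$. Put $\phi'=\Phi|_C$ and $\delta_i=\Phi_*\Gamma_i$. Then $\delta_i\neq0$, because $(t_i,0)$ is a point of indeterminacy.

Away from the fiber over $0$ we have chosen an isomorphism $\Phi^*L_j\cong\pi^*\cO(e_j\cdot\infty)$. It extends across the point $\infty\in C$, because a section $u$ with $u(x)\neq0$ generates both sides there. Hence
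$$\pi^*\cO(e_j\cdot\infty)\cong\Phi^*L_j\otimes\cO\Big(\sum_iE_{ij}\Big)$$
for divisors $E_{ij}$ supported on $\Gamma_i$. Restricting to $C$ gives $F_j=\prod_i(t-t_i)^{E_{ij}\cdot C}F_j'$. Intersecting with $\Gamma_i$ gives $L_j\cdot\delta_i=-E_{ij}\cdot\Gamma_i$. This equals $E_{ij}\cdot C$, since $E_{ij}$ has degree zero on the whole fiber.
\end{proof}

As $L_0$ is very ample, $s=0$ exactly when the polynomials in $F_0$ have no common zero, and in that case $F_0$ recovers the map. Thus $M_d(Y,x)$ is an open subset of $Z_d$, and $\dim Z_d=-K_Y\cdot d$. Define
$$Q_d=\{F\in Z_d\mid F_j(f_j)=0\text{ for }j=1,\ldots,r\}.$$
Since $f_j(x)=0$, the polynomial $F_j(f_j)$ has degree less than $e_j$. So $Q_d$ is cut out in $Z_d$ by $\sum_{j\geq1}e_j$ weighted homogeneous equations of positive weight. In the notation of Lemma~\ref{lem:limits}, a point $F\in Z_d$ lies in $Q_d$ if and only if $\phi'$ maps into $X$. In particular $M_d(X,x)$ is an open subset of $Q_d$. We write $\partial Q_d$ for its complement.

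\begin{prop}\label{prop:closure}
We have $\dim\partial Q_d\leq c\cdot d-(\kappa-1)$. The scheme $M_d(X,x)$ is nonempty and dense in $Q_d$.
\end{prop}
\begin{proof}
A point of $\partial Q_d$ is determined by a decomposition of $d$ with $s\geq1$, a map $\phi'\in M_{d'}(X,x)$ and the points $t_1,\ldots,t_s$. There are finitely many decompositions. Since $x$ is very general in $X$, the scheme $M_{d'}(X,x)$ is empty or has dimension $c\cdot d'$; this includes the case $d'=0$. By \eqref{eq:kappa}, each decomposition contributes a set of dimension at most
$$c\cdot d'+s\leq c\cdot d-s(\kappa-1).$$
On the other hand, $Q_d$ contains the origin, and each of its components has dimension at least $\dim Z_d-\sum_{j\geq1}e_j=c\cdot d$. So no component lies in $\partial Q_d$.
\end{proof}

Take $Y=\bP^N$, $L_0=\cO(1)$ and $L_j=\cO(l_j)$, so that we may take $\kappa=\iota$. Here $F_0$ determines the other $F_j$, and $Z_d$ is the affine space of all $F_0$. We obtain the system promised above. Define the degree of a weighted cone of dimension $D$ with Hilbert series $h(u)$ to be $\lim_{u\to1}(1-u)^Dh(u)$.

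\begin{cor}\label{cor:degree}
Let $X\subset\bP^N$ have index $\iota\geq2$. The closure of $M_d(X,x)$ in $Z_d\cong\bC^{(N+1)d}$ is a reduced weighted complete intersection of degree $\langle[pt]\psi^{\iota d-2}\rangle^X_{0,1,d}$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:closure}, the equations of $Q_d$ define a complete intersection containing the smooth scheme $M_d(X,x)$ as a dense open subscheme. It is therefore reduced. Its Hilbert series is $\prod_j\prod_{k=1}^{l_jd}(1-u^k)\big/\prod_{k=1}^d(1-u^k)^{N+1}$, so its degree is the right-hand side of \eqref{eq:point}.
\end{proof}

\section{Connectedness and irreducibility}\label{sec:connected}

We now exploit the small number of equations of $Q_d$. The tool is the following theorem; see \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2} or \cite[Section 3.1]{FOV99}.

\begin{thm}[Grothendieck's connectedness theorem]\label{thm:Groth}
Let $R$ be a complete Noetherian local domain of dimension $D$, and let $g_1,\ldots,g_k$ lie in its maximal ideal. If $\Spec R/(g_1,\ldots,g_k)$ is the union of two closed subsets, neither containing the other, then their intersection has dimension at least $D-k-1$.
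\end{thm}

\begin{prop}\label{prop:meet}
Assume \eqref{eq:kappa} with $\kappa\geq2$. If $M_d(X,x)$ is reducible, then the closure of each of its components meets $\partial Q_d$ in dimension at least $c\cdot d-1$.
\end{prop}
\begin{proof}
The coordinate ring of $Z_d$ is a positively graded domain. Its completion $R$ at the origin is the direct product of the graded pieces, and is again a domain, as one sees from lowest order terms.

Let $Q'$ be the closure of a component of $M_d(X,x)$, and let $Q''$ be the union of the closures of the others. Then $Q_d=Q'\cup Q''$ by Proposition~\ref{prop:closure}. All components of $Q'$, $Q''$ and $Q'\cap Q''$ are $\bC^\times$-invariant and so pass through the origin. Passing to $R$ therefore preserves dimensions, and neither of $Q'$, $Q''$ comes to contain the other. Theorem~\ref{thm:Groth} gives
$$\dim(Q'\cap Q'')\geq\dim Z_d-\sum_{j\geq1}e_j-1=c\cdot d-1.$$
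Since $M_d(X,x)$ is smooth, its components are disjoint. Hence $Q'\cap Q''\subset\partial Q_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lefschetz} and Theorem~\ref{thm:main}(1)]
We may take $\kappa=3$. By Proposition~\ref{prop:closure}, $M_d(X,x)$ is nonempty and $\dim\partial Q_d\leq c\cdot d-2$. By Proposition~\ref{prop:meet}, $M_d(X,x)$ is irreducible. Theorem~\ref{thm:Lefschetz} follows by Subsection~\ref{subsec:based}, and Theorem~\ref{thm:main}(1) is the case $Y=\bP^N$.
\end{proof}

\section{Lines and monodromy in index two}\label{sec:index2}

Throughout this section $X\subset\bP^N$ has dimension $n\geq3$ and index $2$. We organize the components of the schemes $M_d(X,x)$ into a semigroup, show that it is generated by lines, and then find relations.

\subsection{The semigroup of components}

Call a genus zero stable map {\em free} if all of its noncontracted components are free. Then $H^1(C,\phi^*T_X(-p))=0$ for every smooth point $p$ of the domain $C$. The free stable maps form an open substack $\cU_d\subset\Mbar_{0,1}(X,d)$ on which the evaluation map is smooth. In each fiber of this map, the stable maps with irreducible domain are dense.

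Let $B\subset X$ be the union of the non-free lines. It is a proper closed subset. Put $X^\circ=X\setminus B$. The evaluation map $\Mbar_{0,1}(X,1)\to X$ is finite and \'etale over $X^\circ$.

Call a free stable map $\phi:C\to X$ {\em transverse} if $\phi^{-1}(B)$ is a finite set of smooth points of $C$, at each of which $B$ is a smooth divisor met transversally by $\phi$. This is an open condition. It holds on a dense subset of $\cU_d$, by generic smoothness and because the map from the universal curve to $X$ is smooth at irreducible free curves.

Fix a very general point $x\in X^\circ$, and let $\cU_d(x)$ be the fiber of $\cU_d$ over $x$. We may assume the following for all $d$. The transverse maps are dense in $\cU_d(x)$, and the connected components of the fibers of $\cU_d\to X$ form a finite covering space over a Zariski neighborhood of $x$.

Let $P_d$ be the set of connected components of the smooth stack $\cU_d(x)$. It is also the set of components of $M_d(X,x)$. In particular $\cL:=P_1$ is the set of the $m$ lines through $x$. Given two pointed stable maps through $x$, attach both at their marked points to a contracted $\bP^1$ carrying a new marked point. This operation makes
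$$P=\bigsqcup_{d\geq1}P_d$$
a commutative semigroup; associativity follows from the connectedness of $\Mbar_{0,4}$.

We will use the following {\em sliding construction} twice. Let $(C,p,\phi)$ be an irreducible curve in $a\in P$, and attach a line at a point $t\in\phi^{-1}(X^\circ)$. As $t$ moves along a path in $\phi^{-1}(X^\circ)$, the line follows by path lifting, and we obtain a path of free stable maps through $x$. When $t=p$, the stable map represents $a+\ell$, where $\ell\in\cL$ is the line reached at that moment.

\begin{prop}\label{prop:generate}
Every element of $P_d$ with $d\geq2$ contains the union of a free curve of degree $d-1$ and a free line. The semigroup $P$ is generated by $\cL$.
\end{prop}
\begin{proof}
For each $\ell\in\cL$, the $d$-fold covers of $\ell$ form a family of dimension $2d$, and hence a component of $M_d(X,x)$. By Lemma~\ref{lem:lines}, $M_d(X,x)$ is reducible. So, by Proposition~\ref{prop:meet}, the closure $Q'$ of any component meets $\partial Q_d$ in dimension at least $2d-1$.

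A point of $\partial Q_d$ has the form $F_0=gF_0'$, where $g$ is monic of degree $k\geq1$ and $F_0'$ comes from a map $\phi'\in M_{d-k}(X,x)$. For fixed $k$ these points form a set of dimension $2d-k$. Hence there is a component $M'$ of $M_{d-1}(X,x)$ such that $Q'$ contains $(t-t_1)F_0'$ for all $t_1\in\bC$ and all $\phi'\in M'$.

Choose $t_1$ with $\phi'(t_1)\in X^\circ$, and approach this point of $Q'$ along a curve of maps. As in the proof of Lemma~\ref{lem:limits}, the limit stable map is $\phi'$ with a curve of degree one attached at $t_1$. That curve is a line meeting $X^\circ$, so it is free. This proves the first claim. Sliding the line to the marked point shows that our component is $a'+\ell$ with $a'\in P_{d-1}$ and $\ell\in\cL$. The second claim follows by induction on $d$.
\end{proof}

In particular $|P_d|\leq\binom{d+m-1}{m-1}$.

\subsection{Relations from monodromy}

Let $G$ be the image of $\pi_1(X^\circ,x)$ in the permutation group of $\cL$. Monodromy over small Zariski neighborhoods of $x$ acts on the sets $P_d$ and respects addition. By Proposition~\ref{prop:generate}, it defines an action of $G$ on $P$ with $g(\sum\ell_i)=\sum g\ell_i$. The free components of $\Mor_d(\bP^1,X)$ correspond to the $G$-orbits in $P_d$, and the Manin components correspond to the fixed points.

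For a transverse map $(C,p,\phi)$ in $a\in P$, consider the image of
$$\pi_1(\phi^{-1}(X^\circ),p)\to G.$$
In a family of transverse maps, the punctures stay distinct and avoid the nodes. A nearby punctured fiber collapses onto the special one by contracting vanishing cycles, and this collapse is surjective on fundamental groups. So the image is locally constant. The transverse maps in $a$ form a connected set, and therefore the image is a subgroup $K_a\subset G$ depending only on $a$. We say that $a$ is {\em full} if $K_a=G$.

\begin{lem}\label{lem:monodromy}
Let $a,b\in P$, $\ell\in\cL$ and $g\in G$.
\begin{enumerate}
\item $K_{a+b}$ is generated by $K_a$ and $K_b$, and $K_{ga}=gK_ag^{-1}$.
\item If $g\in K_a$, then $a+\ell=a+g\ell$.
\item If $a$ is fixed by $G$, then $a$ is full and $a+b$ is fixed by $G$.
\end{enumerate}
\end{lem}
\begin{proof}
The first half of (1) is van Kampen's theorem. For the second half it is then enough to treat a line. Represent $g$ by a loop in the open set over which all lines are transverse, and transport the punctured line along the loop.

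For (2), choose an irreducible transverse curve in $a$, and slide $\ell$ around a loop on it which represents $g$.

For (3), note that every divisorial component of $B$ is ample, so it meets $\ell$. Thus $K_\ell$ contains the image of a meridian of each such component. As $X$ is simply connected, the conjugates of these meridians generate $\pi_1(X^\circ,x)$. So the conjugates of $K_\ell$ generate $G$. If $a$ is fixed, then $K_a$ is normal by (1) and contains some $K_\ell$, so $K_a=G$. Finally, write $b$ as a sum of lines and apply (2) to each. This gives $g(a+b)=a+gb=a+b$.
\end{proof}

Let $O\subset\cL$ be a $G$-orbit. The sum $\sigma$ of all lines in $O$ is fixed by $G$. For $k\geq|O|$, let $\alpha^O_k\in P_k$ be the sum of $\sigma$ and any $k-|O|$ lines of $O$, repetitions allowed. By Lemma~\ref{lem:monodromy}, it does not depend on the choice, it is fixed and full, and
$$\alpha^O_k+\alpha^O_{k'}=\alpha^O_{k+k'},\qquad\alpha^O_k+\ell=\alpha^O_{k+1}\quad\text{for }\ell\in O.$$

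\subsection{Relations from non-free lines}

Monodromy does not relate lines in different orbits. For that we pass through the non-free lines. Fix an orbit $O$ and write $\alpha_k=\alpha_k^O$.

Suppose that a stable map is a smooth point of $\Mbar_{0,0}(X,d)$, so that it lies on a unique irreducible component. We say that it has {\em type} $a\in P_d$ if this is the free component given by the orbit of $a$.

\begin{lem}\label{lem:glue}
Let $C$ be a stable map of type $a$. Attach a free curve $T$ of type $\alpha_k$ at a smooth point of $C$. If $C\cup T$ is a smooth point of the moduli stack, then it has type $a+\alpha_k$.
\end{lem}
\begin{proof}
The evaluation map is smooth at $T$, so $T$ follows any small deformation of the pointed curve $C$. We may thus assume that $C$ is free. Consider all pairs of pointed free curves, of types $a$ and $\alpha_k$, whose marked points have the same image. This space is smooth over the irreducible space of the first curves. Its general fiber is irreducible, because $\alpha_k$ is fixed by $G$. So it is irreducible, and it contains pairs whose union represents $a+\alpha_k$.
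\end{proof}

Let $U\subset X$ be the set of points lying on a very free curve of type $\alpha_k$ for some $k$. It is open.

\begin{lem}\label{lem:veryfree}
The set $U$ is nonempty.
\end{lem}
\begin{proof}
For a free map $\phi:\bP^1\to X$, let $\nu(\phi)=h^1(\phi^*T_X(-2))$ be the number of trivial summands of $\phi^*T_X$. The positive summands define a subspace of codimension $\nu(\phi)$ in $T_X$ at each point of the curve. Let $\nu$ be the minimum of $\nu(\phi)$ over all free curves of all types $\alpha_k$. Fix $k$ for which it is attained. It is then attained on a dense open set of curves of type $\alpha_k$.

Suppose that two such curves pass through a point $y$ and define different subspaces of $T_yX$. Glue them at $y$, and twist the pullback of $T_X$ down by one point on each component. Then $h^1$ is the codimension of the sum of the two subspaces, which is less than $\nu$. A smoothing has type $\alpha_{2k}$ by Lemma~\ref{lem:glue}, and by semicontinuity it contradicts the minimality of $\nu$.

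So the subspaces depend only on $y$. They define a saturated subsheaf $\mathcal{D}\subset T_X$ of corank $\nu$. A general curve $\phi$ of type $\alpha_k$ avoids the locus where $T_X/\mathcal{D}$ is not locally free, since this locus has codimension at least two. Then $\phi^*\mathcal{D}$ is the positive part of $\phi^*T_X$, so $\det(T_X/\mathcal{D})$ has degree zero on $\phi$. As $\Pic(X)=\bZ H$, this line bundle is trivial. Hence $X$ carries a nonzero holomorphic $\nu$-form. Since $X$ is Fano, $\nu=0$.
\end{proof}

Let $\ell\subset X$ be any line, free or not. A {\em comb} over $\ell$ is obtained by attaching finitely many {\em teeth} at distinct points of $\ell$. Each tooth is required to be an immersed free curve of some type $\alpha_k$, not tangent to $\ell$ at the node. A comb is an unramified stable map and so has a normal bundle $\cN$. By \cite[Lemma 2.6]{GHS03}, the restriction of $\cN$ to a component is obtained from the normal bundle of that component by allowing, at each node, a simple pole in the direction of the other branch. In particular $\cN$ is globally generated on every tooth.

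Call the comb {\em good} if $\cN|_\ell$ is ample. Since the normal bundle of a line has degree zero, a good comb has at least one tooth. Adding teeth to a good comb gives a good comb.

For a good comb and points $y,y'\in\ell$ other than the nodes, $\cN(-y)$ is globally generated and $H^1(\cN(-y-y'))=0$. So a good comb is a smooth point of the moduli stack, and all its nodes can be smoothed while keeping $y$ on the curve. The smoothing has ample normal bundle, so it is very free. In particular a good comb has a type.

Teeth follow any small motion of $\ell$ and of the points of attachment, because the evaluation map is smooth at each tooth. A good comb therefore extends to a family of good combs of constant type over all nearby lines.

\begin{lem}\label{lem:combs}
Every line in $X$ carries a good comb.
\end{lem}
\begin{proof}
Let $y\in U$. A double cover of a very free curve of type $\alpha_k$ through $y$ degenerates to two copies of that curve, so it has type $\alpha_{2k}$. For this cover $\phi$, all summands of $\phi^*T_X$ have degree at least two. Let $\phi(p)=y$. Then $H^1(\phi^*T_X(-2p))=0$ and $H^1(\phi^*T_X(-p-2p'))=0$ for all $p'$. So, among the deformations sending $p$ to $y$, the derivative at any given point varies freely. A general such deformation is an immersion with a general tangent direction at $y$.

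Suppose that a line $\ell$ meets $U$. If a comb over $\ell$ is not good, there is a nonzero homomorphism $\theta:\cN|_\ell\to\cO_\ell$. Attach a new tooth at a general point of $\ell\cap U$, in a direction on which $\theta$ does not vanish. Then $\theta$ does not extend to the enlarged bundle, so $h^0(\cN|_\ell^\vee)$ drops. After finitely many steps we reach a good comb. Its nodes can be chosen to avoid any given point of $\ell$.

It remains to show that $U=X$. Let $\cF$ be the Fano scheme of lines of $X$, and let $\cF_O\subset\cF$ be the irreducible component containing the lines of $O$. Suppose that $\ell\in\cF_O$ meets $U$, and take a good comb over $\ell$ whose teeth have total degree $k$. It extends to nearby free lines in $\cF_O$, so it has type $\alpha_{k+1}$ by Lemma~\ref{lem:glue}. Smoothing it through any given point of $\ell$ shows that $\ell\subset U$.

The family $\cF_O$ covers $X$, and $X$ has Picard number one. By \cite[IV.4.14]{K96}, two general points of $X$ are joined by a chain of at most $n$ lines of $\cF_O$. As $\cF_O$ is proper, this holds for any two points. Since $U$ is nonempty by Lemma~\ref{lem:veryfree}, we get $U=X$.
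\end{proof}

\begin{prop}\label{prop:exchange}
For all sufficiently large $k$, we have $\alpha^O_k+\ell=\alpha^O_k+\ell'$ for all $\ell,\ell'\in\cL$.
\end{prop}
\begin{proof}
For $a,b\in P$, write $a\sim b$ if $a+\alpha_j=b+\alpha_{j'}$ for some $j,j'$. This is an equivalence relation. By Lemma~\ref{lem:monodromy}(2), $ga+\alpha_j=a+\alpha_j$ for all $g\in G$. So the type of a stable map has a well-defined equivalence class.

Take two good combs over the same line. After a small motion their nodes are distinct, and we can form the good comb with the teeth of both. By Lemma~\ref{lem:glue}, its type is equivalent to the type of each of the two. Together with Lemma~\ref{lem:combs}, this assigns an equivalence class to every line. The assignment is locally constant on $\cF$ in the classical topology, because good combs extend to nearby lines.

By Debarre and Manivel \cite[Th\'eor\`eme 2.1]{DM98}, the Fano scheme of lines of any complete intersection is connected if the numbers $2(N-1)-\sum_j(l_j+1)$ and $N-2-r$ are both positive. Here they are $n-1$ and $n-2$. So the assignment is constant.

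By Lemma~\ref{lem:glue}, the class assigned to $\ell\in\cL$ is the class of $\ell$ itself. Hence $\ell\sim\ell'$. Comparing degrees gives $\alpha_j+\ell=\alpha_j+\ell'$ for some $j$. Adding lines of $O$, we get the same equality for all larger indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The first two assertions follow from Proposition~\ref{prop:generate}. For the last one, choose $k\geq m$ such that Proposition~\ref{prop:exchange} holds for every orbit and every index at least $k$. Fix an orbit $O_0$, and let $d\geq m(k+1)$. The element $\alpha_d^{O_0}\in P_d$ is fixed by $G$. We show that it is the only one.

Let $a\in P_d$ be fixed, and write it as a sum of lines. Let $b$ be the sum of the distinct lines that occur, each taken once. By Lemma~\ref{lem:monodromy}, $K_b=K_a=G$. At least $mk$ summands remain, so at least $k$ of them lie in a single orbit $O$. Since $b$ is full, Lemma~\ref{lem:monodromy}(2) lets us replace these by any $k$ lines of $O$. Therefore $a=\alpha_k^O+b'$ for some $b'\in P_{d-k}$.

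By Proposition~\ref{prop:exchange} for $O$, we may replace $b'$, one line at a time, by any element of $P_{d-k}$. Since $d-k\geq k$, we may choose $\alpha^{O_0}_{d-k}$. Proposition~\ref{prop:exchange} for $O_0$ now gives
$$a=\alpha^{O_0}_{d-k}+\alpha^O_k=\alpha^{O_0}_d.\qedhere$$
\end{proof}

\section{Discussions}\label{sec:discussions}

\subsection{Index one and the mirror map}

Conjecture~\ref{conj:GMC} is not proved here for $\iota=1$. This is also the first case in which the $I$- and $J$-functions differ. By \cite{G96}, they satisfy $I_X=e^{mq/z}J_X$ with $m=\prod_jl_j!$. If $J_d$ denotes the coefficient of $(q/z)^d$ in the $H^0$-component of $J_X$, then \eqref{eq:point} is replaced by
$$\frac{\prod_j(l_jd)!}{(d!)^{N+1}}=\sum_{k=0}^d\frac{m^k}{k!}\,J_{d-k}.$$
The geometry changes in the same way. The points $gF_0'$ with $\deg g=k$ form a set of dimension $(d-k)+k=d$ whenever $M_{d-k}(X,x)$ is nonempty. So $Q_d$ is still a complete intersection, but it has irreducible components inside $\partial Q_d$. The connectedness theorem then allows a free component to degenerate by shedding a line. Lines are not free in index one, so the proof of Proposition~\ref{prop:generate} breaks down.

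\subsection{Non-free components}

Our method sees only the curves through a very general point. It says nothing about the components of $\Mor_d(\bP^1,X)$ that sweep out proper subvarieties. These do occur for special $X$, as in the Fermat example of the introduction. For a general hypersurface they are excluded in \cite{RY19} when $\iota\geq3$. To exclude them when $\iota=2$, one would need to bound the dimension of $Q_d$ at special points $x$ as well.

\end{document}
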